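\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=22truemm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{ntt}[Thm]{Notation}
\newtheorem{Step}{Step}
\theoremstyle{remark}
\newtheorem{ex}[Thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\def\A{\mathbb{A}}\def\G{\mathbb{G}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}
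\def\O{\mathcal{O}}\def\K{\mathcal{K}}\def\X{\mathcal{X}}\def\W{\mathcal{W}}
\def\R{\mathcal{R}}\def\F{\mathcal{F}}\def\cG{\mathcal{G}}\def\cS{\mathcal{S}}
\def\a{\mathfrak{a}}\def\b{\mathfrak{b}}

\begin{document}

\title[$\Theta$-stratification beyond KSBA]{Canonical degenerations of non-log canonical varieties and a $\Theta$-stratification beyond the KSBA moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Harder--Narasimhan theory for reduced $\Q$-Gorenstein varieties of any dimension whose canonical class is ample, trivial or anti-ample, with no bound on their singularities. If such a variety is not semi-log canonical, it has a unique optimal degeneration, given by the log canonical modification of its affine cone. These degenerations form a $\Theta$-stratification of the moduli stack. In the canonically polarized case, the semistable locus is the KSBA moduli stack. We also factor stable reduction canonically into finitely many modifications of Langton type along the optimal degenerations.
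\end{abstract}

\section{Introduction}

In geometric invariant theory, an unstable point has a worst one-parameter degeneration \cite{Kempf}, and the types of these degenerations stratify the unstable locus. The Harder--Narasimhan filtration plays the same role for sheaves. Halpern-Leistner \cite{HL} isolated the common structure as a \emph{$\Theta$-stratification} of an algebraic stack, where $\Theta=[\A^1/\G_m]$. It is the structure needed for semistable reduction in the style of Langton \cite{AHLH}. Odaka \cite{Od24} extended that reduction to irrational directions, over toric bases, in order to make the degenerations and modifications that occur in K-stability canonical.

For moduli of varieties, maps from $\Theta$ are test configurations, and the picture is known in part.
\begin{itemize}
\item The stack of \emph{klt} Fano varieties has a $\Theta$-stratification whose semistable locus is the K-moduli stack \cite{BHLLX,LXZ}.
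\item If $K_X$ is ample or trivial, then K-semistability is equivalent to being semi-log canonical (slc) \cite{Od12,Od13,OX}. So the KSBA moduli stack is a semistable locus.
\end{itemize}
In the second case, it is natural to ask whether the unstable varieties have optimal degenerations and whether these stratify the stack. For curves, this is posed in \cite[Problem 6.8]{AHL}. We give a positive answer for reduced varieties of every dimension.

Here is an outline of the results. Fix $\kappa\in\{1,0,-1\}$. Let $\K=\K_\kappa$ be the stack of reduced $S_2$ varieties $X$, Gorenstein in codimension one, with an ample $\Q$-line bundle $L$ such that $K_X\sim\kappa L$, together with their reduced flat limits (Definition \ref{def:stack}). We write $\DF$ for the Donaldson--Futaki invariant and $\|\cdot\|$ for the minimum norm, as used in \cite{BHLLX}. We write $A(v)$ for the log discrepancy of a valuation $v$ on the affine cone $\Spec\bigoplus_mH^0(X,L^m)$.

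\begin{Thm}[cf.\ Theorems \ref{thm:opt}, \ref{thm:theta}, \ref{thm:mod} and Corollary \ref{cor:ksba}]
Work over an algebraically closed field of characteristic $0$, in any dimension $n\ge1$.
\begin{enumerate}[(i)]
\item If $X\in\K$ is not slc, then $\DF/\|\cdot\|$ attains a negative minimum on the test configurations of $X$ in $\K$. The minimizer is unique up to rescaling and change of linearization. It is the finitely generated filtration
\[
\ord_X(s)=\inf_{A(v)<0}\frac{v(s)}{-A(v)},\qquad s\in H^0(X,L^m).
\]
\item These minimizers form a $\Theta$-stratification of $\K$ whose semistable locus is the slc locus. In particular, the KSBA moduli stack is the semistable locus of a $\Theta$-stratification of the stack of reduced canonically polarized varieties.
\item Let $\X\to(C,0)$ be a family in $\K$ over a smooth curve, with slc general fiber. It has canonical modifications $\X_c$, indexed by the rational numbers $0\le c\le 1-\mathrm{lct}(\X;X_0)$, which begin with $\X$ and end with an slc family. The central fiber changes only at finitely many values of $c$. Between two consecutive ones, it is the optimal degeneration of the central fiber at the earlier value.
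\end{enumerate}
\end{Thm}

We make three comments on the statement.

First, the degenerations stay in $\K$: the polarization of the central fiber is again $\kappa$-canonical. This is why we pass to the cone. There the canonical class is trivial, and the log canonical algebra of the cone turns out to be the Rees algebra of the optimal degeneration.

Second, unlike in the klt theory, the optimal direction is always rational, and no second norm is needed for uniqueness. On the other hand, the central fiber can be reducible and non-normal, even if $X$ is normal. So reducible varieties have to be treated from the start.

Third, we do not treat non-reduced schemes, which are allowed in the stack of curves of \cite[Problem 6.8]{AHL}. Also, for $\kappa=-1$ our semistable locus consists of all slc Fano varieties, so it is larger than the K-semistable locus.

The relation with earlier works is discussed further at the end of the paper.

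\section{Generalities on canonical filtrations}\label{sec:2}

This section is preparatory. The first subsection is local and does not use gradings. The second introduces the stack and its test configurations. The base field $k$ is algebraically closed of characteristic $0$.

\subsection{Setup of the cones}

\begin{ntt}\label{not}
A \emph{$K$-trivial scheme} is a reduced equidimensional affine $k$-scheme $W$ of finite type, with a section $\sigma$ that generates $\omega_W$ outside a closed subset of codimension at least $2$. We also fix a non-zero-divisor $t\in\O(W)$ such that $W_0=(t=0)$ is reduced, allowing $t=1$. We put $\Omega=\sigma/t$.

Let $\nu\colon V\to W$ be the normalization. On $V$ we have $\dv\Omega=-B$, where $B\geq0$ is the sum of the conductor and $\dv t$. Let $\Nlc(V,B)$ be the non-lc locus.

Unless stated otherwise, a \emph{valuation} is a valuation $v=c\cdot\ord_G$ of the function field of a component of $V$, where $G$ is a prime divisor on some birational model and $c\in\Q_{\ge0}$. It takes the value $\infty$ on functions vanishing on that component. We put
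\[
A(v)=c\,(1+\ord_G\Omega).
\]
If $v$ is centered on $W$, that is, $v\ge0$ on $\O(W)$, this is the log discrepancy for $(V,B)$.
\end{ntt}

We use the following known results.

\begin{Thm}\label{thm:known}
\begin{enumerate}[(a)]
\item \emph{(\cite{OX}, \cite[Theorem 1.3, Remark 3.4]{FH})} There is a unique projective birational $\pi\colon Y\to V$ such that $(Y,\Delta)$ is lc and $K_Y+\Delta$ is $\pi$-ample. Here $\Delta$ is the reduced divisor formed by the exceptional divisors and the strict transform of $B$. On $Y$ we have $\dv\Omega=-\Delta-F$, where $F=\sum a_iF_i\ge0$ is supported in $\Delta$ and $-F$ is $\pi$-ample. Moreover $\pi(F)=\Nlc(V,B)$.
\item \emph{(\cite{OX}, \cite[Theorem 1.5]{FH})} Suppose $(V,B)$ is the normalization of a demi-normal pair $(W',B')$ with $B'\ge0$ and $K_{W'}+B'\sim0$. Then $(Y,\Delta)$ is the normalization of an slc pair $(Y',\Delta')$ which is projective and birational over $W'$, and isomorphic to $W'$ at the generic points of the nodal locus.
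\item \emph{(\cite{Kaw}, \cite[Theorem 1.4]{FH})} Let $S$ be a component of $B$ of coefficient $1$. Then $(V,B)$ is lc near $S$ if and only if $(S^\nu,-\dv\Res_S\Omega)$ is lc.
\item \emph{(\cite[Theorem 4.9, Corollary 7.21]{Kol13})} On an open set where $(W,W_0)$ is slc, $W_0$ is slc.
\item \emph{(\cite[\S3.3]{Kol13})} Suppose two components of $\Delta$ pass through a codimension $2$ point of $Y$. Then $(Y,\Delta)$ is \'etale locally toric there, with $\Delta$ the full toric boundary.
\end{enumerate}
\end{Thm}

We apply (c) \'etale locally to single branches of $S$. It then compares log canonicity at a point of $S^\nu$ and at its image in $V$.

\begin{defn}
For $\lambda\in\Q_{\ge0}$, set
\[
\a_\lambda(V)=\{f\in\O(V)\mid v(f)+\lambda A(v)\ge0\text{ for all $v$ centered on $W$}\}
\]
and $\a_\lambda(W)=\a_\lambda(V)\cap\O(W)$. For an integer $e>0$, put $\Rees_e(V)=\bigoplus_{j\ge0}\a_{j/e}(V)$, and define $\Rees_e(W)$ in the same way.
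\end{defn}

Since $(Y,\Delta)$ is lc, every $v$ centered on $W$ satisfies
\begin{equation}\label{eq:AF}
A(v)=A_{(Y,\Delta)}(v)-v(F)\ge-v(F).
\end{equation}
Equality holds for the components of $\Delta$. Hence
\begin{equation}\label{eq:a}
\a_\lambda(V)=H^0(Y,\lfloor-\lambda F\rfloor)=\{f\in\O(V)\mid \ord_{F_i}f\ge\lambda a_i\text{ for all }i\}.
\end{equation}
The same argument works on any log resolution, with $F$ replaced by the part of $-\dv\Omega$ in excess of coefficient $1$. So $\a_\lambda$ is defined over any field of characteristic $0$ and commutes with field extension.

To descend from $V$ to $W$, we need the following condition:
\[
(*)\qquad \Nlc(V,B)=\nu^{-1}(Z)\text{ for a closed }Z\subset W,\text{ and }W\setminus Z\text{ is demi-normal.}
\]

\begin{lem}\label{lem:sat}
If $W$ is $S_2$, then $W$ satisfies $(*)$. If also $W_0$ is $K$-trivial for the form $\Res\Omega$, then $W_0$ satisfies $(*)$, with the subset $Z\cap W_0$.
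\end{lem}

\begin{proof}
At a singular point of codimension $1$, $W$ is a Gorenstein curve singularity. The pole orders of $\sigma$ on the branches are the conductor exponents, which are positive.

Suppose $\sigma$ has a simple pole on a branch with parameter $z_1$. The residues of $\sigma$ add up to zero, so there is a second branch, with parameter $z_2$. The form $dz_1/z_1-dz_2/z_2$ is a section of the dualizing sheaf. On the first branch we see that it is a unit multiple of $\sigma$. So there are exactly two branches, both with exponent $1$, and the point is a node. Thus either the point is a node, or all its branches have coefficient at least $2$ in $B$.

Let $x\in W$. The points of $\nu^{-1}(x)$ correspond to the components of the strict henselization at $x$, which is connected in codimension $1$ by Hartshorne's theorem. Take two components meeting along a divisor $P$, with corresponding points $x_1,x_2$. If $W$ is not nodal along $P$, then $x_1$ and $x_2$ are both non-lc. If it is nodal, the two residues of $\Omega$ on $P^\nu$ agree up to sign. By Theorem \ref{thm:known}(c), $x_1$ is then lc if and only if $x_2$ is.

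So $\Nlc(V,B)$ is the preimage of its image $Z$. The complement of $Z$ is $S_2$ and nodal in codimension $1$. The last assertion follows from Theorem \ref{thm:known}(c),(d).
\end{proof}

\begin{prop}\label{prop:fg}
Assume $(*)$. Then $\Rees_e(W)$ is finitely generated, and $\Rees_e(V)$ is a finite module over it.
\end{prop}

\begin{proof}
Let $\O(W')\subset\O(V)$ be the ring of functions that are regular on $W\setminus Z$. It is cut out by the gluing conditions at the generic points of the nodal locus of $W\setminus Z$. So $W'$ is demi-normal, and $W'\to W$ is finite and an isomorphism outside $Z$. Let $B'$ be the polar divisor of $\Omega$ on $W'$, and take $(Y',\Delta')$ from Theorem \ref{thm:known}(b).

For divisible $j$, the divisor $j(K_{Y'}+\Delta')$ is globally generated. Its sections have the form $f\,\Omega^{\otimes j}$ with $f\in\O(W')\cap\a_j(V)$. So there are $f_1,\dots,f_r\in\O(W')$ which generate $\O_Y(-jF)$.

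These functions vanish on $\pi(F)=\nu^{-1}(Z)$. Hence some powers $f_i^N$ lie in the conductor of $\O(W)\subset\O(W')$, and so in $\a_{jN}(W)$. As $-F$ is ample, $\Rees_e(V)$ is finite over the $\O(W)$-subalgebra generated by the $f_i^N$. This gives both assertions.
\end{proof}

The next lemma is an asymptotic extension theorem. It controls the filtration in families.

\begin{lem}[key lemma]\label{lem:key}
Suppose $W_0$ is $K$-trivial for $\Res\Omega$, and let $V_0$ be its normalization. Restriction maps $\a_\lambda(V)$ into $\a_\lambda(V_0)$, and $\Rees_e(V_0)$ is a finite module over the image of $\Rees_e(V)$.
\end{lem}

\begin{proof}
Let $T$ be the normalization of the strict transform of $W_0$ on $Y$. Then $T\to V_0$ is projective and birational. By adjunction,
\[
\dv(\Res\Omega)=-\Delta_T-F|_T
\]
with $(T,\Delta_T)$ lc. A component of $F|_T$ lies over an intersection of two components of $\Delta$. By Theorem \ref{thm:known}(e), it has coefficient $1$ in $\Delta_T$.

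The proof of \eqref{eq:a} therefore gives $\a_\lambda(V_0)=H^0(T,\lfloor-\lambda F|_T\rfloor)$. The lemma follows because $-F$ is ample and $T\to Y$ is finite.
\end{proof}

\subsection{The stack, test configurations and examples}

Fix $n\ge1$ and $\kappa\in\{1,0,-1\}$. To handle $\Q$-line bundles in families, we follow Abramovich--Hassett \cite{AH}. Thus a \emph{polarized variety} $(X,L)$ is a proper cyclotomic stack with a polarizing line bundle. Concretely, $X=[(W(X)\setminus\{o\})/\G_m]$, where
\[
R(X)=\bigoplus_{m\ge0}H^0(X,L^m),\qquad W(X)=\Spec R(X),
\]
and $o$ is the vertex. By \cite[\S3]{AH}, flat families of such objects form an algebraic stack, locally of finite type. It is locally a quotient of a quasi-projective scheme by an affine group, so its diagonal is quasi-affine.

\begin{defn}\label{def:stack}
An object of $\K^+$ over $S$ consists of the following data:
\begin{enumerate}[(i)]
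\item a flat family $f\colon(X,L)\to S$ of polarized varieties with geometrically reduced, connected fibers of pure dimension $n$;
\item a line bundle $M$ on $S$;
\item a homomorphism $\tau\colon L^\kappa\to\omega_{X/S}\otimes f^*M$ which, on every fiber, is an isomorphism outside a closed subset of codimension at least $2$.
\end{enumerate}
Let $\K^\circ\subset\K^+$ be the open substack where the fibers are $S_2$ and have trivial stabilizers in codimension $1$. Let $\K$ be the scheme-theoretic closure of $\K^\circ$ in $\K^+$.
\end{defn}

By duality, $\tau$ is the same as a quotient $R^nf_*L^\kappa\to M$, and this description commutes with base change. The conditions in (i) and (iii) are open. So $\K^+$ is open in the projectivization of $R^nf_*L^\kappa$ over the stack of \cite{AH}. In particular it is algebraic, locally of finite type, with quasi-affine diagonal.

By \cite[\S5]{AH}, $\K^\circ$ parametrizes $\Q$-Gorenstein families, in Koll\'ar's sense, of reduced $S_2$ varieties that are Gorenstein in codimension $1$ and satisfy $K_X\sim\kappa L$. For $\kappa=\pm1$, absorbing $M$ into $L$ gives $\K\simeq\K'\times B\G_m$, where $\K'$ is the version with $M$ trivialized.

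For $X\in\K^+(k)$, the map $\tau$ gives a form $\sigma$, homogeneous of degree $-\kappa$, which makes $W(X)$ a $K$-trivial scheme. We write $\a_\lambda(X)=\a_\lambda(W(X))$. These are homogeneous ideals.

Now take a family $\X$ over a smooth affine curve $C$, and a uniformizer $t$ at $0\in C$ with no other zero. Put $\R=\bigoplus_{m\ge0}H^0(\X,L^m)$. The \emph{total cone} $\W=\Spec\R$, with $\Omega=\sigma\wedge dt/t$, is as in Notation \ref{not}. The ring $\R/t\R$ is a subring of $R(X_0)$, equal to it in large degrees.

We record two elementary facts.
\begin{enumerate}
\item[(F1)] Let a flat polarized family over $C$ have reduced fibers and lie in $\K$ over $C\setminus0$. Suppose that $t^{b}\sigma$ generates the relative dualizing sheaf at the generic points of the central fiber, for some $b$. Then the family, with $t^b\tau$, lies in $\K$. Indeed, the dualizing sheaf is $S_2$, so $t^b\tau$ extends. The total space is Cohen--Macaulay at the codimension $1$ points of the central fiber, so $t^b\tau$ is an isomorphism there.
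\item[(F2)] The total space of $L^{-1}$, with zero section $H$, is a modification of the cone. If $\ell$ is a fiber coordinate, $\sigma$ is locally $\ell^{-\kappa}\,d\ell/\ell$ times a generator of the dualizing sheaf of $X$. So, if $X$ is slc, every $v$ centered on the cone satisfies $A(v)+\kappa v(H)\ge0$. Also $v(s)\ge m\,v(H)$ for $s$ of degree $m$. If $v$ is $\G_m$-invariant and $b\in\Q$, then $v+b\deg$ is a valuation with $A(v+b\deg)=A(v)-\kappa b$.
\end{enumerate}

\begin{lem}\label{lem:star}
For $X\in\K(k)$, the cone $W(X)$ satisfies $(*)$, and $X$ is slc if and only if $Z\subset\{o\}$. If $X$ is slc and $\kappa=\pm1$, then $X\in\K^\circ$.
\end{lem}

\begin{proof}
Write $X$ as the central fiber of a family $\X\to C$ whose other fibers lie in $\K^\circ$. Since $X$ is reduced, $\X$ is $S_2$. Its total cone $\W$ is then $S_2$, because $\R$ is the ring of all functions on the punctured cone.

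By Lemma \ref{lem:sat}, $W_0=\Spec\R/t\R$ satisfies $(*)$. The finite bijection $W(X)\to W_0$ is an isomorphism outside $o$. It is also an isomorphism at $o$ if $W_0$ is $S_2$ there. The first two assertions follow.

Suppose $X$ is slc and $\kappa=\pm1$. At the generic points of $X$ the family is smooth, so a stabilizer there would act trivially on a neighborhood in $\X$. Thus $\X$ has trivial stabilizers in codimension $1$. Being $S_2$, it is the canonical covering stack of its coarse space. The coarse central fiber is smooth or nodal in codimension $1$, so the relative dualizing sheaf of the coarse family is invertible at those points. Hence $X$ has no stabilizers in codimension $1$.
\end{proof}

A \emph{test configuration} of $X$ will always mean a map $\Theta\to\K$ with generic point $X$, that is, a $\G_m$-equivariant family in $\K$ over $\A^1_u$. It defines a $\Z$-filtration $\F$ of $R(X)$ by
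\[
\ord_\F(s)=\max\{j\mid u^{-j}s\text{ is regular}\}.
\]
It also defines an integer $a=a(\F)$ such that $u^{-a}\sigma$ generates the relative dualizing sheaf in codimension $1$. The filtration determines the test configuration. In large degrees, $\gr_\F R(X)$ is the section ring of the central fiber.

The central fiber is reduced. So $\ord_\F=\min_iw_i$, where the $w_i$ are the restrictions to $R(X)$ of the orders of vanishing along its components. Each $w_i$ is a $\G_m$-invariant valuation, possibly trivial \cite[Lemma 4.1]{BHJ}. The corresponding order of vanishing $\tilde w_i$ is the monomial extension of $w_i$ with $\tilde w_i(u)=1$. Its log discrepancy for $\sigma\wedge du/u$ is therefore $A(w_i)$ (cf.\ \cite[Proposition 4.11]{BHJ}). Hence
\begin{equation}\label{eq:comp}
A(w_i)=a\quad\text{for all }i.
\end{equation}
The converse also holds.

\begin{lem}\label{lem:tc}
Let $w_1,\dots,w_r$ be $\G_m$-invariant valuations with the same value $A(w_i)=a$. Suppose that $\min_iw_i$ is a finitely generated $\Z$-filtration $\F$ of $R(X)$, finite on non-zero elements. Then $\F$ is a test configuration, and $a(\F)=a$.
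\end{lem}

\begin{proof}
We have $\ord_\F(s^N)=N\ord_\F(s)$, so $\gr_\F R(X)$ is reduced. Let $\mathcal N=\bigoplus_{j\in\Z}\F^ju^{-j}$. The ideal $u\mathcal N$ is the intersection of the centers of the monomial extensions $\tilde w_i$. So each minimal prime of $u$ is such a center. The local ring there is a discrete valuation ring, and so its valuation is $\tilde w_i$. Thus $u^{-a}\sigma$ is a generator at the generic points of the central fiber, and (F1) applies.
\end{proof}

For a linearly bounded filtration $\F$, let $\wt_\F(m)=\sum_\lambda\lambda\dim\gr^\lambda_\F R_m$. We define
\[
E(\F)=\lim\frac{\wt_\F(m)}{m\dim R_m}
\]
when the limit along sufficiently divisible $m$ exists. For a test configuration, set
\[
\lambda_{\min}(\F)=\inf_{0\ne s\in R_m,\ m>0}\frac{\ord_\F(s)}m,\qquad
\|\F\|=E(\F)-\lambda_{\min}(\F),\qquad
\DF(\F)=a(\F)+\kappa E(\F).
\]
Here $\|\F\|$ is the minimum norm as defined in \cite{BHLLX}. On the compactified test configuration we have $K_{\bar\X/\P^1}=\kappa\bar L+a\bar\X_0$. So the intersection formula of Wang and Odaka (see \cite[\S3]{BHJ}) shows that $\DF$ is the usual Donaldson--Futaki invariant.

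By (F2), $\|\F\|$ and $\DF(\F)$ are unchanged by the \emph{twist} $\ord_\F\mapsto\ord_\F+b\deg$. Both scale linearly under rescaling. We allow rational rescalings and twists.

The following is a graded form of Rees's multiplicity theorem.

\begin{lem}\label{lem:rees}
Let $\cG$ be a rescaled test configuration of $X$. Let $\F$ be a linearly bounded multiplicative filtration of $R(X)$, given in large degrees, such that $E(\F)$ exists. Assume $\ord_\F\ge\ord_\cG-C$ for a constant $C$. Then $E(\F)\ge E(\cG)$, and equality implies $\ord_\F\le\ord_\cG$.
\end{lem}

\begin{proof}
The total weight of $\F$ is at least the sum of the $\F$-orders of any basis. Taking a basis adapted to $\cG$ gives the inequality.

Suppose $\ord_\F(s)\ge\ord_\cG(s)+\epsilon$ with $s\in R_m$ and $\epsilon>0$. The initial form $\bar s$ does not vanish on some component of the reduced central fiber. So, for divisible $j$, multiplication by $\bar s^j$ on $\gr_\cG R_{jm}$ has rank at least $\delta j^n$, with $\delta>0$ fixed.

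Hence $R_{2jm}$ has a $\cG$-adapted basis which contains at least $\delta j^n$ elements of the form $s^jg$. Each of them satisfies $\ord_\F\ge\ord_\cG+j\epsilon-C$. Therefore
\[
\wt_\F(2jm)\ge\wt_\cG(2jm)+\epsilon\delta j^{n+1}-O(j^n),
\]
and $E(\F)>E(\cG)$.
\end{proof}

\begin{ex}\label{ex}
Let $\kappa=1$. Suppose the only singularity of $X$ is an ordinary hypersurface point $x$ of multiplicity $d=n+1+b$, with $b\ge1$. Let $p\colon X'\to X$ be its blow-up, with exceptional divisor $G$, and assume that $K_{X'}+G=p^*K_X-bG$ is ample. Then $\a_\bullet(X)$ is the filtration
\[
s\mapsto\min\{m,\ \mathrm{mult}_x(s)/b\},\qquad s\in R_m.
\]
It degenerates $X$ to the union of $X'$ and the projective cone over $G$, and
\[
E=1-\frac{d\,b^n}{(n+1)K_X^n}.
\]
For a smoothing with smooth total space, the modifications of Theorem \ref{thm:mod} end at $c=b/d$.
\end{ex}

\section{The $\Theta$-stratification theorem}

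\subsection{Optimal degenerations}

For $X\in\K(k)$ and $s\in R(X)$, put $\ord_X(s)=\sup\{\lambda\mid s\in\a_\lambda(X)\}$. The basic observation is that this filtration lies below all the destabilizing ones:
\begin{equation}\label{eq:min}
\lambda_{\min}(\F)\ge0\ \text{ and }\ a(\F)<0\quad\Longrightarrow\quad\ord_\F\ge|a(\F)|\cdot\ord_X.
\end{equation}
Indeed, the valuations $w_i$ of $\F$ are then centered on the cone. They have $A(w_i)=a(\F)$ by \eqref{eq:comp}, so the claim is the definition of $\a_\lambda$.

If $X$ is slc, (F2) gives $A\ge0$ on the cone when $\kappa\le0$, and $\ord_X=\deg$ when $\kappa=1$. For every $X$ with $\kappa=1$ we have $\ord_X\le\deg$, since the degree valuations have $A=-1$.

Suppose $X$ is not slc. Then $Z$ is a closed cone strictly containing $o$. By $(*)$, every component of $V$ is non-lc over $o$, and so carries some $F_i$. By \eqref{eq:a},
\[
\ord_X=\min_i\ \ord_{F_i}/a_i,
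\]
and this is finite on non-zero elements. Let $e=e(X)>0$ be such that the values of $e\cdot\ord_X$ generate $\Z$. We write $\F_X$ for the filtration $e\cdot\ord_X$. We write $E(X)$ and $\wt_X$ for the invariants of $\ord_X$.

\begin{Thm}[Optimal degeneration]\label{thm:opt}
If $X\in\K(k)$ is slc, then $\DF(\F)\ge\kappa\|\F\|$ for all test configurations $\F$. If $X$ is not slc, the following hold.
\begin{enumerate}[(i)]
\item $\F_X$ is a test configuration, with $a(\F_X)=-e$ and $\lambda_{\min}(\F_X)=0$.
\item Every test configuration $\F$ with $\|\F\|>0$ satisfies
\[
\frac{\DF(\F)}{\|\F\|}\ \ge\ \kappa-\frac1{E(X)}.
\]
Equality holds if and only if $\F$ is obtained from $\F_X$ by rescaling and twisting. The right side is smaller than $\min\{\kappa,0\}$.
\item The central fiber $X_0$ of $\F_X$ is not slc, and $\F_{X_0}$ is the filtration by the weights of the induced $\G_m$-action.
\end{enumerate}
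\end{Thm}

\begin{proof}
Twist $\F$ so that $\lambda_{\min}(\F)=0$. Then $\|\F\|=E(\F)$ and $\DF(\F)=a(\F)+\kappa\|\F\|$.

If $X$ is slc, then $a(\F)\ge0$. For $\kappa\le0$ this is because $A\ge0$. For $\kappa=1$, a negative $a(\F)$ would give $\lambda_{\min}(\F)>0$ by \eqref{eq:min}. This proves the first assertion.

(i) The valuations $e\cdot\ord_{F_i}/a_i$ are $\G_m$-invariant, because $Y$ is unique. They all have $A=-e$. So Lemma \ref{lem:star}, Proposition \ref{prop:fg} and Lemma \ref{lem:tc} show that $\F_X$ is a test configuration. Some section of positive degree does not vanish on $Z$, so $\lambda_{\min}(\F_X)=0$.

(ii) Lemma \ref{lem:rees}, applied to the trivial filtration and $\ord_X$, gives $E(X)>0$. For $\kappa=1$, applying it to $\ord_X$ and $\deg$ gives $E(X)<1$. This proves the last sentence.

If $a(\F)\ge0$, the ratio is at least $\kappa$. Otherwise rescale so that $a(\F)=-1$, which makes the ratio $\kappa-1/E(\F)$. By \eqref{eq:min} and Lemma \ref{lem:rees}, $E(\F)\ge E(X)$, with equality only if $\ord_\F=\ord_X$.

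(iii) The total cone $\W$ of $\F_X$ carries the form $\Omega=u^e\sigma\wedge du/u$. Let $s$ be homogeneous with $\ord_X(s)=\lambda$, and put $\tilde s=u^{-e\lambda}s$. A valuation $v$ centered on $\W$ is centered on $W(X)\times\A^1$, and hence on $Y\times\A^1$. The pair $(Y\times\A^1,\ \Delta\times\A^1+Y\times0)$ is lc. Therefore
\[
v(\tilde s)+\lambda A_\Omega(v)=v(s)+\lambda A_{\sigma\wedge du/u}(v)\ \ge\ v(s)-\lambda v(F)\ \ge\ 0 .
\]
So $\tilde s\in\a_\lambda(\W)$. By Lemma \ref{lem:key}, the initial form of $s$ lies in $\a_\lambda(X_0)$. Thus $e\cdot\ord_{X_0}$ is at least the weight filtration in large degrees. By taking powers, the same holds in all degrees.

The weight filtration is a test configuration of $X_0$ with $a=-e$ and $\lambda_{\min}=0$. So $X_0$ is not slc, by the second paragraph of this proof. The reverse inequality is \eqref{eq:min}.
\end{proof}

\subsection{The stratification}

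We recall the definitions from \cite[\S2.1]{HL}. Write $\Filt(\mathcal M)=\mathrm{Map}(\Theta,\mathcal M)$. A \emph{$\Theta$-stratum} is an open and closed substack $\cS\subset\Filt(\mathcal M)$ on which the evaluation $\mathrm{ev}_1$ is a closed immersion into $\mathcal M$.

A \emph{$\Theta$-stratification} consists of an increasing open cover $\mathcal M_{\le\gamma}$, indexed by a totally ordered set with least element $0$, and of a $\Theta$-stratum in each $\mathcal M_{\le\gamma}$ for $\gamma>0$. The complement of this stratum must be $\bigcup_{\gamma'<\gamma}\mathcal M_{\le\gamma'}$. Every point must have a least index. The semistable locus is $\mathcal M_{\le0}$.

For our stacks, $\mathrm{ev}_1$ is representable, separated and locally of finite type \cite[\S1.1]{HL}. In characteristic $0$, an open and closed substack on which $\mathrm{ev}_1$ is finite and radicial is already a $\Theta$-stratum \cite[\S2.1]{HL}.

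If $X$ is not slc, finite generation shows that $\wt_X(m)$ is a quasi-polynomial for $m\gg0$. Let $\overline\wt_X\in\Q[m]$ be the average of its constituent polynomials, and put
\[
\gamma(X)=\big(1/E(X),\ \overline\wt_X\big).
\]
We order these pairs lexicographically, comparing polynomials by their values at large $m$. For slc $X$ we put $\gamma(X)=0$, the least index. The index set consists of the values that occur. Invariants of non-closed points are those of the geometric fibers.

\begin{Thm}\label{thm:theta}
The sets $\K_{\le\gamma}=\{X\mid\gamma(X)\le\gamma\}$ are open. Together with the test configurations $\F_X$, they form a $\Theta$-stratification of $\K$. Its semistable locus is the slc locus.
\end{Thm}

\begin{proof}
We divide the proof into three steps. The main one is Step 2, which uses the key lemma.

\begin{Step}[Generic constancy]
Consider a family in $\K$ over an integral base $S$ of finite type, with generic point $\eta$. We claim that $\gamma$ is constant on a dense open $U\subset S$. We also claim that, if $X_\eta$ is not slc, the $\F_{X_p}$ for $p\in U$ form a family $\Theta\times U\to\K$.

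After shrinking $S$, the normalization of the cone and a log resolution of it commute with passage to fibers. If $X_\eta$ is slc, then all fibers are slc by Lemma \ref{lem:star}.

Otherwise no fiber is slc. The test configuration $\F_{X_\eta}$ is defined over $k(\eta)$, so it spreads out to a map $\Theta\times U\to\K$. This gives test configurations $\F_p$ with $a=-e$, $\lambda_{\min}=0$, and the same graded dimensions in large degrees.

Choose finitely many generators $g_j\in\a_{\lambda_j}(X_\eta)$ of the Rees algebra, truncated to large degrees. Membership in $\a_{\lambda_j}$ is tested on the log resolution. So $g_j|_{X_p}\in\a_{\lambda_j}(X_p)$ for general $p$. Thus $\ord_{\F_p}\le e\cdot\ord_{X_p}$, and \eqref{eq:min} gives equality. This proves the claim.
\end{Step}

\begin{Step}[Specialization]
Let $\X\to(C,0)$ be a family in $\K$ over a smooth curve, with $X_\eta$ not slc. We claim that $\gamma(X_0)\ge\gamma(X_\eta)$. We also claim that, in the case of equality, $\F_{X_\eta}$ extends to a map $\Theta\times\Spec\O_{C,0}\to\K$ with special fiber $\F_{X_0}$.

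By properness and Theorem \ref{thm:known}(c), $X_0$ is not slc. Let $V$ be the normalization of the total cone, with generic fiber $V_\eta$. Let $V_0$ be the normalization of $W(X_0)$. The ring $R'=\O(V)/t$ is reduced, because $V$ is normal and is smooth over $C$ at the generic points of its central fiber. So $R(X_0)_m\subset R'_m\subset\O(V_0)_m$ for $m\gg0$.

Filter $R'$ by the images $\F^\lambda$ of the saturated submodules $\O(V)\cap\a_\lambda(V_\eta)$. Then
\begin{equation}\label{eq:dim}
\dim\F^\lambda R'_m=\dim\a_\lambda(V_\eta)_m .
\end{equation}
The inclusions $R(X_0)_m\subset R'_m$ and $R(X_\eta)_m\subset\O(V_\eta)_m$ have codimension $O(m^{n-1})$, and all weights are $O(m)$. So \eqref{eq:dim} shows that the restriction of $\F$ to $R(X_0)$ has
\[
E(\F)=E(X_\eta).
\]

Next, $\F^\lambda$ contains the image of $\a_\lambda(V)$. Fix $N$ such that $\ord_{X_0}$ takes values in $\frac1N\Z$. Consider two extended Rees algebras, with $j$ ranging over $\Z$: that of the filtration $R'\cap\a_{j/N}(V_0)$, and that of the images of $\a_{j/N}(V)$. By Lemma \ref{lem:key}, the first is finite over the second. They agree after inverting the Rees parameter, so a fixed power of that parameter multiplies the first into the second. This means that
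\[
\ord_\F\ge\ord_{X_0}-C'
\]
for a constant $C'$. Lemma \ref{lem:rees} now gives $E(X_\eta)\ge E(X_0)$.

If this inequality is strict, we are done. Otherwise, Lemma \ref{lem:rees} gives $\F^\lambda R(X_0)_m\subset\a_\lambda(X_0)$ for $m\gg0$. Consider the saturated submodules
\[
\cG^\lambda\R_m=\R_m\cap\a_\lambda(X_\eta).
\]
Their reductions modulo $t$ lie in $\F^\lambda$, and hence in $\a_\lambda(X_0)$. So, for $m\gg0$ and all $\lambda$,
\[
\dim\a_\lambda(X_\eta)_m\le\dim\a_\lambda(X_0)_m .
\]
Integrating in $\lambda$ gives $\wt_{X_\eta}(m)\le\wt_{X_0}(m)$. Thus $\gamma(X_\eta)\le\gamma(X_0)$.

Suppose equality holds. Then $\wt_{X_\eta}(m)=\wt_{X_0}(m)$ for all large $m$. So $\cG^\lambda\R_m$ reduces exactly to $\a_\lambda(X_0)_m$ for these $m$. In particular, $e(X_\eta)=e(X_0)=:e$.

Consider the algebra $\bigoplus_{m,j}\cG^{j/e}\R_m\,u^{-j}$, truncated to large $m$. In each degree $m$ it is finite and free over $\O_{C,0}[u]$. Modulo $(t,u)$ it is a truncation of $\gr R(X_0)$. So it is finitely generated, by the graded Nakayama lemma. It defines a flat equivariant family over $\Spec\O_{C,0}[u]$ which restricts to $\F_{X_\eta}$ and $\F_{X_0}$.

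View $u^e\tau$ as a functional on $R^nf_*L^\kappa$. Its values lie in
\[
\O_{C,0}[u^{\pm1}]\cap k(\eta)[u]=\O_{C,0}[u],
\]
so it extends to the whole family. Over $t=0$ it is the functional belonging to $\F_{X_0}$. So the family lies in $\K^+$. The base is reduced and its dense open subset $(u\ne0)$ maps to $\K$, so the family lies in $\K$.
\end{Step}

\begin{Step}[The strata]
By Step 1, $\gamma$ is constructible on every finite type scheme over $\K$. By Step 2, it does not decrease under specialization along curves. Hence $\K_{\le\gamma}$ is open.

Fix $\gamma>0$. Let $\cS_\gamma\subset\Filt(\K_{\le\gamma})$ consist of the pairs $(X,\F)$ satisfying the following conditions:
\begin{itemize}
\item $a(\F)<0$ and $\lambda_{\min}(\F)\ge0$;
\item the weights of $\F$ generate $\Z$;
\item $\big(|a(\F)|/E(\F),\ \overline\wt_\F/|a(\F)|\big)=\gamma$.
\end{itemize}
These conditions depend only on $a(\F)$ and on the dimensions of $\gr^j_\F R_m$ for $m\gg0$. These data are locally constant. So $\cS_\gamma$ is open and closed.

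We claim that the points of $\cS_\gamma$ are exactly the pairs $(X,\F_X)$ with $\gamma(X)=\gamma$. Such a pair lies in $\Filt(\K_{\le\gamma})$ by Theorem \ref{thm:opt}(iii), and it satisfies the three conditions.

Conversely, let $(X,\F)\in\cS_\gamma$. Then $X$ is not slc. For $\kappa\le0$ this is because the valuations of $\F$ have $A<0$. For $\kappa=1$, an slc $X$ would have $E(\F)\ge|a(\F)|$ by \eqref{eq:min}, whereas the first entry of $\gamma$ exceeds $1$.

By \eqref{eq:min}, $1/E(X)\ge|a(\F)|/E(\F)$. Since $\gamma(X)\le\gamma$, this is an equality. Lemma \ref{lem:rees} gives $\ord_\F=|a(\F)|\cdot\ord_X$. Hence $\F=\F_X$ and $\gamma(X)=\gamma$, which proves the claim.

So $\mathrm{ev}_1\colon\cS_\gamma\to\K_{\le\gamma}$ is universally injective, with image $\{\gamma(X)=\gamma\}$. Over a finite type base, Step 1 and noetherian induction give finitely many locally closed subschemes that cover this image and lift to $\cS_\gamma$. By injectivity, the lifts cover the source. So $\mathrm{ev}_1$ is of finite type.

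Properness can now be tested on smooth curves. Take a curve in $\K_{\le\gamma}$ whose generic point lifts to $\cS_\gamma$. By Step 2, its special point also has index $\gamma$, and the lift extends. Thus $\mathrm{ev}_1$ is finite and radicial on $\cS_\gamma$, and $\cS_\gamma$ is a $\Theta$-stratum.
\end{Step}
\end{proof}

\begin{cor}\label{cor:ksba}
Let $\kappa=1$. The stack $\K'$ of reduced canonically polarized $n$-folds has a $\Theta$-stratification whose semistable locus is the KSBA stack of stable $n$-folds, with its usual scheme structure. The filtration attached to an unstable point is the unique primitive minimizer of $\DF/\|\cdot\|$.
\end{cor}

\begin{proof}
We have $\K\simeq\K'\times B\G_m$. A connected component of $\Filt(\K)$ is the product of a component of $\Filt(\K')$ with a copy of $B\G_m$. So the stratification descends to $\K'$. By Lemma \ref{lem:star}, the slc locus lies in the open substack $\K^\circ$. There the scheme structures of $\K$ and $\K^+$ agree. So the semistable locus of $\K'$ is the stack of Koll\'ar families of stable varieties \cite[\S6]{AH}. The last assertion is Theorem \ref{thm:opt}(ii).
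\end{proof}

\subsection{Canonical modifications along the stratification}

Let $\X\to(C,0)$ be a family in $\K$ whose fibers over $C\setminus0$ are slc. We shrink $C$ around $0$ when needed. Let $\W=\Spec\R$ be the total cone. Let $\Val$ be the set of valuations $v$ centered on $\W$ with $v(t)=1$, and put
\[
c_{\max}=-\min\{A(v)\mid v\in\Val\text{ is not centered at the vertex}\}=1-\mathrm{lct}(\X;X_0).
\]
The minimum is attained by a $\G_m$-invariant divisor on a log resolution. We have $c_{\max}\ge0$, with equality if and only if $X_0$ is slc.

For rational $c\in[0,c_{\max}]$, we make a base change $t\mapsto t^{1/d}$ with $d$ sufficiently divisible, and we set
\begin{equation}\label{eq:Rc}
\R_c=\{f\in\R[1/t]\mid v(f)\ge0\text{ for all }v\in\Val\text{ with }A(v)\le-c\}.
\end{equation}
We keep the normalization $v(t)=1$. The form $\sigma\wedge dt/t$ only changes by a constant under the base change, so $A$ is unchanged.

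\begin{Thm}[Canonical semistable reduction]\label{thm:mod}
\begin{enumerate}[(i)]
\item The ring $\R_c$ defines a family $\X_c$ in $\K$, which agrees with the base change of $\X$ away from $0$. We have $\R_0=\R$ and $(\R_c)_{c'}=\R_{c+c'}$.
\item The central fiber $X_c$ of $\X_c$ is slc if and only if $c=c_{\max}$.
\item There are rational numbers $0=c_0<c_1<\dots<c_l=c_{\max}$ such that, for $c_i<c<c_{i+1}$, the polarized variety $X_c$ is the central fiber of $\F_{X_{c_i}}$.
\end{enumerate}
\end{Thm}

For $\kappa=1$, the family $\X_{c_{\max}}$ is the stable model, by its uniqueness. For $\kappa=0$, it is an slc Calabi--Yau model that is canonically attached to $\X$.

\begin{proof}
The scheme $\W$ is $S_2$, so Lemma \ref{lem:sat} and Proposition \ref{prop:fg} apply. Put $\b_\lambda=\a_\lambda(\W)$, and let $(Y,\Delta)$ and $F$ be as in Theorem \ref{thm:known}(a). Since $\Delta$ contains the support of $\dv t$, the normalized base change of $(Y,\Delta)$ is crepant and lc. We keep the same notation for it.

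\setcounter{Step}{0}
\begin{Step}[Proof of (i)]
The case $c=0$ is clear, because the central fiber is reduced. Let $c>0$, and let $\R'$ be the integral closure of
\[
\R\big[t^{-c\lambda}\b_\lambda\ :\ \lambda\in\Z_{>0}\big]
\]
in $\R[1/t]$. It is of finite type. The ideal $\b_\lambda$ generates $\O_Y(-\lambda F)$ for divisible $\lambda$. So $v\in\Val$ is centered on $\Spec\R'$ if and only if $v(F)\ge c$.

The ring $\R'$ is cut out of $\R[1/t]$ by finitely many valuations $w\in\Val$, namely the divisors over $t=0$ on its normalization. We claim that they all have $A(w)=-c$.

Take $N$ divisible, and form the normalized blow-up of $Y$ along the ideal $\O_Y(-NF)+(t^{cN})$. Let $Y_c$ be its open subset where $t^{cN}$ generates this ideal. By the valuative criterion, $Y_c\to\Spec\R'$ is proper and birational. So $w$ is a divisor on $Y_c$. There are two cases.

Suppose $w$ is a divisor on $Y$. It is then a component of $\Delta$, so $A(w)=-w(F)\le-c$. If $w(F)>c$, all the new generators $t^{-c\lambda}\b_\lambda$ vanish on the center of $w$. That center is then finite over a subset of $Z\cap W_0$, which has dimension at most $n$. This is impossible, as the center has dimension $n+1$.

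Suppose $w$ is exceptional over $Y$. The ideal locally has two generators, so the center of $w$ on $Y$ has codimension $2$, and $w(F)=c$. The ideal is not principal at the generic point of this center, and both generators have divisors supported in $\Delta$. So two components of $\Delta$ pass through that point. By Theorem \ref{thm:known}(e), $w$ is toric, and hence is an lc place of $(Y,\Delta)$. Then \eqref{eq:AF} gives $A(w)=-c$. This proves the claim.

By \eqref{eq:AF}, every $v\in\Val$ with $A(v)\le-c$ is centered on $\Spec\R'$. Together with the claim, this gives $\R'=\R_c$. The degree $0$ part of $\R_c$ is the ring of the base curve, because $c\le c_{\max}$. So $\R_c$ defines a flat proper polarized family.

Enlarge $d$ so that all the $w$ take values in $\frac1d\Z$. By Abhyankar's lemma, this remains true after the base change. Then $\R_c/t^{1/d}\R_c$ is reduced. By the claim, $t^c\sigma$ is a generator at the generic points of the central fiber. So (F1) shows that $\X_c$ lies in $\K$.

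The log discrepancy on the new total cone is $A+c$. Its set of normalized centered valuations lies between $\{v\in\Val\mid A(v)\le-c\}$ and $\Val$. So $(\R_c)_{c'}=\R_{c+c'}$ follows from \eqref{eq:Rc}.
\end{Step}

\begin{Step}[Proof of (ii)]
We show that $c_{\max}(\X_c)=c_{\max}-c$. A valuation computing $c_{\max}$ is centered on $\Spec\R_c$. It is not centered at the vertex there, since $\R\subset\R_c$. This gives the inequality $\ge$.

For the converse, argue as in (F2), using the sub-lc pair $(\X,(1-c_{\max})X_0)$. We get
\[
A(v)+\kappa v(H)\ge-c_{\max}\qquad\text{for all }v\in\Val.
\]
This settles the case $\kappa\le0$.

Let $\kappa=1$. Suppose that an invariant $v$, centered on $\Spec\R_c$, has $A(v)=-c_{\max}-b$ with $b>0$. Then $v(H)\ge b$. So $v-b\deg$ lies in $\Val$, and it has $A=-c_{\max}\le-c$. By \eqref{eq:Rc}, $v\ge b\deg$ on homogeneous elements of $\R_c$. Thus $v$ is centered at the vertex, as required.
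\end{Step}

\begin{Step}[Small $c$]
Assume $c_{\max}>0$. We show that $X_c$ is the central fiber of $\F_{X_0}$ for $0<c\ll1$.

Filter $\bar R=\R/t\R$ by $\ord_{X_0}$. By Lemma \ref{lem:sat} and Proposition \ref{prop:fg}, the reduced algebra $\gr\bar R$ is finitely generated. Choose homogeneous $f_j\in\R$ of positive degree whose initial forms generate it, and let $\lambda_j$ be their orders. Put
\[
\R''=\R\big[t^{-c\lambda_j}f_j\big].
\]

Let $P$ be one of finitely many bihomogeneous generators of the relations in $\gr\bar R$, and let $\mu$ be its weight. It lifts to a relation
\[
P(f)=Q(f)+t\,h,\qquad h\in\R,
\]
in which all monomials of $Q$ have weight greater than $\mu$. Divide this by $t^{c\mu}$. If $c\mu<1$, we see that $P$ vanishes on the elements $t^{-c\lambda_j}f_j$ modulo $t^{1/d}$.

So, for small $c$, the ring $\R''/t^{1/d}\R''$ is a quotient of $\gr\bar R$. The two have the same Hilbert function, so they are equal. In particular the central fiber of $\R''$ is reduced, and $\R''$ is integrally closed in $\R[1/t]$. It remains to show that $\R''=\R_c$.

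Let $g\in\b_\lambda$ be one of finitely many generators of $\Rees_1(\W)$. By Lemma \ref{lem:key}, $g=Q(f)+th$, where all monomials of $Q$ have weight at least $\lambda$. So $t^{-c\lambda}g\in\R''$ if $c\lambda\le1$. Hence $\R_c\subset\R''$ for small $c$.

Conversely, Lemma \ref{lem:key} and Proposition \ref{prop:fg} give relations
\[
f_j^N+\sum_{i=1}^Ng_if_j^{N-i}\in t\R,\qquad g_i\in\b_{i\lambda_j}.
\]
If $cN\lambda_j\le1$, dividing by $t^{cN\lambda_j}$ shows that $t^{-c\lambda_j}f_j$ is integral over $\R_c$. Hence $\R''\subset\R_c$ for small $c$.
\end{Step}

\begin{Step}[Finiteness]
By (i), (ii) and Step 3, it suffices to show that $X_c$ is constant on each of finitely many open intervals whose complement is a finite set of rational numbers.

We use branchvarieties, that is, reduced projective schemes with a finite map to $\P^N$. Those with a fixed Hilbert polynomial form a proper stack with finite diagonal \cite{AK}. Let $\mathrm{Br}$ be its coarse space.

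Let $g_j\in\b_{\lambda_j}$, for $1\le j\le N$, be homogeneous of degree $m_j>0$ and generate $\Rees_1(\W)$ over its part of degree $m=0$. Let $r$ be a common multiple of the $m_j$, and let $z$ be a variable of degree $1$. For $t\ne0$ and $u\neq0$, the formula
\[
\big[\,z^r:(u^{-\lambda_1}g_1)^{r/m_1}:\dots:(u^{-\lambda_N}g_N)^{r/m_N}\big]
\]
makes the fiber of $\Proj\R[z]$ over $t$ into a branchvariety. So we obtain a rational map $\varphi\colon C\times\A^1_u\dashrightarrow\mathrm{Br}$.

By Step 1, $\Proj\R_c[z]$ extends this family along the arc $u=t^c$, with reduced central fiber. So that central fiber is the limit of $\varphi$ along the arc.

Finitely many point blow-ups resolve $\varphi$ over the origin. Hence $\varphi$ is regular at all the fixed points of some toric blow-up of the $(t,u)$-plane. Its fan has finitely many rays, all of rational slope. Between two consecutive slopes, the arcs $u=t^c$ pass through the same fixed point. So the branchvariety is constant on that interval.

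Its affine part $(z\ne0)$ is $\Spec\R_c/t^{1/d}\R_c$, which is reduced and finite over $\A^N$. In characteristic $0$, the Euler derivation of $\A^N$ has at most one lift to such a scheme. So the grading is determined as well. Hence $X_c$ is constant on the interval.
\end{Step}
\end{proof}

\subsection*{Notes: relation with earlier works}

\begin{enumerate}
\item The use of log canonical modifications to destabilize a non-slc variety is due to Odaka and Odaka--Xu \cite{Od13,OX}. They blow up $X\times\A^1$ with a small perturbation of the polarization. This proves instability, but the central fiber does not in general stay in $\K$, and optimality is not addressed. The geometry behind Lemma \ref{lem:key} is that of their gluing construction.
\item The ideals $\a_\lambda$ are closely related to the local volumes of \cite{BdFF,Zhang}. Numerical criteria for simultaneous canonical modifications appear in \cite[Chapter 5]{Kol23}. Step 2 of Theorem \ref{thm:theta} is in the same spirit, but it also controls the whole filtration.
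\item The normalization by the minimum norm, and the general plan of constructing strata from minimizers, follow \cite{BHLLX}. There the varieties are klt and Fano, and finite generation comes from \cite{LXZ}.
\item For Gorenstein curves with a non-nodal singularity, isotrivial degenerations to curves with a $\G_m$-action are constructed by Tasin--Viviani \cite{TV}, in their study of the Hassett--Keel program.
\item The reduction theorems of \cite[\S6]{AHLH} and \cite[\S3]{Od24} take strata as their input, and Theorem \ref{thm:theta} supplies such strata. We do not use those theorems. The numbers $c_i$ of Theorem \ref{thm:mod} are analogues of the critical value in \cite[\S3.2]{Od24}, whose uniqueness is proved there for quotients by a torus. The passage to a toric surface in Step 4 follows the viewpoint of that paper. The use of the minimal model program to improve a degeneration step by step goes back to \cite{LX}.
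\end{enumerate}

\end{document}
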